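\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\newtheorem{thrm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{defi}{Definition}
\newtheorem{lem}{Lemma}
\def\obs{{\flushleft\bf Remark. }}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\J{\mathcal{J}}
\def\T{\mathcal{T}}
\def\fy{\varphi}
\def\z{\zeta}
\def\Re{\mathrm{Re}\,}
\def\Im{\mathrm{Im}\,}
\def\tr{\mathrm{tr}\,}
\def\Ric{\mathrm{Ric}}

\begin{document}

\title[The flag curvature of the Teichm\"uller metric]{Jacobi fields along complex geodesics and the flag curvature of the Teichm\"uller metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{AMS classification: 30F60, 32F45, 53C60.}

\begin{abstract}
We show that the flag curvature of the Teichm\"uller metric lies in $[-4,8)$, whatever the genus and the number of punctures, and that it takes positive values. The mean of its Ricci curvature is computed in terms of Lyapunov exponents. The same bounds hold, and are optimal, for the Kobayashi metrics of strongly convex domains, among which only that of the ball has constant Ricci curvature.
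\end{abstract}

\maketitle

\section{Introduction}

The Kobayashi metric of a complex manifold is rarely Hermitian. Where it is smooth and strongly convex it is a Finsler metric, and the behaviour of its geodesics is governed by the {\it flag curvature}, which replaces the sectional curvature. There are two classical examples: strongly convex domains \cite{le1}, and Teichm\"uller spaces, where the Kobayashi metric is the Teichm\"uller metric \cite{roy}. In both, every geodesic lies in a totally geodesic holomorphic disc, so the curvature of the complex tangent lines is $-4$. These discs have been studied by Finsler methods in \cite{pang}, \cite{ap}, \cite{spiro}.

The problem considered here is to find the curvature of the other flags. For the Hilbert metric, the real counterpart of the Kobayashi metric, it is constant \cite{funk}. For the Teichm\"uller metric one knows that several global forms of negative curvature fail \cite{mas}, \cite{mw}, \cite{fr}. To our knowledge, however, neither an upper nor a lower bound was available for its flag curvature or for its Ricci curvature; the absence of results on the latter is pointed out by Ohta \cite{ohta}. Bounds cannot be deduced from compactness, even at one point of Teichm\"uller space: the curvature involves four derivatives of the norm, and the dual norm is not twice differentiable at quadratic differentials with multiple zeros \cite{roy}.
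\smallskip

We prove (section 4, Theorem \ref{main}) that, in both families of examples and in every dimension, the flag curvature satisfies
$$-4\le K<8.$$
Thus the complex lines are the most negatively curved flags. The constants are optimal for convex domains, as are the accompanying bounds on the Ricci curvature. In every Teichm\"uller space of dimension at least 2, the flag curvature takes all the values in $[-4,2)$ (Theorem \ref{cusp}).

The proof extends the Jacobi fields along a real geodesic to holomorphic sections of the normal bundle of the whole disc that contains it. These sections are described by a variation of Hodge structure (section 3, Theorem \ref{hodge}). The curvature turns out to be an expression in the 3-jet of its period map, which is controlled by Carath\'eodory's coefficient inequality. In Teichm\"uller space the Hodge structure is that of the Prym variety. Its use for the geodesic flow goes back to Kontsevich \cite{kon} and Forni \cite{for}, and it also underlies \cite{abem}, \cite{dum} and \cite{miy}.
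\smallskip

A second consequence of the curvature formula is an identity of Bochner type for the Ricci curvature. Integrated over the moduli space of surfaces of genus $g$ with $k$ punctures, it shows that the mean Ricci curvature is
$$8-7g-3k-3\Lambda^+,$$
where $\Lambda^+\in[0,g]$ is the sum of the non-negative Lyapunov exponents of the Hodge bundle (Theorem \ref{mean}). In genus zero the mean is $8-3k$. For strongly convex domains, the identity characterizes the ball by its Ricci curvature (Theorem \ref{ball}); compare the recent rigidity results \cite{ge}, \cite{llq}, which assume instead that the Kobayashi metric is K\"ahler--Finsler.
\bigskip

Section 2 collects what we need about Jacobi fields in Finsler geometry. The Hodge structure of a complex geodesic is constructed in section 3, and section 4 contains the results on curvature.
\smallskip

Our conventions are these: $n\ge2$ is the complex dimension of the manifold and $m:=n-1$; the unit disc $\D$ carries the metric $|d\z|/(1-|\z|^2)$, of curvature $-4$; $x\cdot y$ is the complex-bilinear product, and $\|\cdot\|$ is the operator norm.

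\section{Finsler geometry of Kobayashi metrics}

Let $F$ be a Finsler metric which, on an open cone of tangent vectors, is smooth and {\it strongly convex}, {\it i.e.} the fibre Hessian $g_v$ of $F^2/2$ is positive definite. Along a geodesic $\gamma$ whose velocity stays in this cone, the Jacobi fields are, in a parallel frame, the solutions of
$$Y''+R_{\dot\gamma}Y=0,$$
where $R_v$ is a $g_v$-symmetric endomorphism and $R_vv=0$ \cite{bcs}.

\begin{defi}
For $v,w$ orthonormal with respect to $g_v$, the {\em flag curvature} is $K(v,w):=g_v(R_vw,w)$, and the {\em Ricci curvature} is $\Ric(v):=\tr R_v$.
\end{defi}

The eigenvalues of $R$ can be read from the zeros of the Jacobi fields, by the following known formula \cite{ag}, \cite{apd}.

\begin{lem}\label{schw}
Let $(\alpha,\beta)\in\R^l\times\R^l$ be linear coordinates on the space of solutions of an equation $Y''+R(t)Y=0$ in $\R^l$. Suppose that a solution vanishes at $t$ if and only if $\alpha+Z(t)\beta=0$. Then $Z'$ is invertible, and $R$ is conjugate to
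$$\tfrac12Z'''Z'^{-1}-\tfrac34(Z''Z'^{-1})^2 .$$
\end{lem}
\begin{proof}
Evaluation at $t$ is onto, so $Y=N(t)(\alpha+Z(t)\beta)$ with $N$ invertible. A non-zero solution vanishing at $t$ has derivative $NZ'\beta\ne0$ there, so $Z'$ is invertible. Both $N$ and $NZ$ solve the equation, hence $2N'Z'+NZ''=0$. It remains to substitute $N^{-1}N'=-\frac12Z''Z'^{-1}$ in
$N^{-1}RN=-(N^{-1}N')'-(N^{-1}N')^2$.
\end{proof}

A {\it complex geodesic} is a holomorphic map $\fy:\D\to M$ that preserves distances. Then $\gamma(t):=\fy(\tanh t)$ is a geodesic of unit speed. We denote by $\J$ the space of Jacobi fields along $\gamma$, and by $\J_0$ the 4-dimensional subspace coming from variations through geodesics of the disc. Let $E$ be the field of tangent planes to the disc along $\gamma$.

\begin{lem}\label{split}
$E$ is parallel and invariant under $R$, and $R|_E$ has the eigenvalues $0$ and $-4$.
\end{lem}
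\begin{proof}
In a frame $e_1,e_2$ of $E$, the elements of $\J_0$ are $\sum f_je_j$, where the 1-jets of the $f_j$ at a given time are arbitrary. The Jacobi equation gives
$$\sum\big(2f_j'e_j'+f_j(e_j''+Re_j)\big)\in E .$$
Hence $e_j'\in E$ at all times, and then $Re_j\in E$. By Lemma \ref{schw}, $R|_E$ is conjugate to the Jacobi operator of $\D$.
\end{proof}

Therefore $\J/\J_0$, of real dimension $4m$, is the space of solutions of an equation $Y''+R^\perp Y=0$ in the normal bundle $TM/E$. The eigenvalues of $R_v$ on $v^\perp$ are $-4$ and the $2m$ eigenvalues of $R_v^\perp$.
\medskip

From now on $(M,F)$ is one of the following two examples.

\smallskip
{\it (T) Teichm\"uller spaces.} Let $M=\T_{g,k}$, of dimension $n=3g-3+k$. The cotangent space at $X$ consists of the integrable holomorphic quadratic differentials, and $F$ is dual to the norm $\int|q|$. We say that $q$ is {\it principal} if its zeros are simple and it has a pole at each puncture. Such differentials form an open set of full measure. Let $\Sigma\to X$ be the compact double cover on which $q=\omega^2$, and $H^1_-$ the anti-invariant part of $H^1(\Sigma,\C)$, of dimension $2n$. We use the following standard facts \cite{hm}, \cite{vee}.

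The class $[\omega]\in H^1_-$ is a local holomorphic coordinate on the set of principal differentials. If $\int|q|=1$, the complex geodesic with initial covector $q$ maps $\z$ to the surface for which $\omega+\z\bar\omega$ is holomorphic on $\Sigma$. The geodesic flow is
\begin{equation}\label{flow}
\omega\longmapsto\cosh t\;\omega+\sinh t\;\bar\omega ,
\end{equation}
and it preserves the set of principal differentials.

The norm $\int|q|$ is a quadratic function of $[\omega]$, so it is real-analytic on this set. Fatou's lemma, applied to second differences, shows that its second derivative in a direction $\phi$ is at least $\int|q|\,(\Im\phi/q)^2$. This is positive unless $\phi\in\R q$. By Legendre duality, $F$ is smooth and strongly convex at the vectors dual to principal differentials. {\it In case (T), curvature is always considered at these vectors.}

\smallskip
{\it (C) Convex domains.} Let $M=\{r<0\}\subset\C^n$ be a bounded convex domain with $C^\infty$ boundary, where $r$ has positive definite real Hessian, and let $F$ be its Kobayashi metric. We use the following results of Lempert \cite{le1}, \cite{le2}.

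$F$ is smooth outside the zero section and equals the Carath\'eodory metric. Each unit vector $v$ is $\fy'(0)$ for a unique complex geodesic $\fy$, which is smooth on $\bar\D$ and maps $\partial\D$ to $\partial M$. There is a {\it dual map} $\tilde\fy$, holomorphic in $\D$ and smooth on $\bar\D$, such that
\begin{equation}\label{dual}
\tilde\fy\cdot\fy'\equiv1,\qquad \tilde\fy=\z\varrho\,\partial r(\fy)\ \mbox{ on }\partial\D,\ \mbox{ with }\varrho>0 .
\end{equation}
Both maps are smooth in $(v,\z)$, and $dF_v=\Re\tilde\fy(0)$. The bundle $\ker\tilde\fy$ has a holomorphic frame which is smooth on $\bar\D$. Moreover $F$ is strongly convex; this will be recovered in (\ref{hess}) below.

\section{The Hodge structure of a complex geodesic}

\begin{defi}
Let $W$ be a complex vector space of dimension $2m$, with an antilinear involution $\xi\mapsto\xi^*$ and a complex symplectic form $\Omega$ such that $\Omega(\xi^*,\eta^*)=-\overline{\Omega(\xi,\eta)}$. A {\em Hodge family} is a holomorphic family $L(\z)$, $\z\in\D$, of Lagrangian subspaces of $W$ on each of which the Hermitian form $\Omega(\xi^*,\xi)$ is positive definite.
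\end{defi}

This is a polarized real variation of Hodge structure of weight one over the disc.

\begin{thrm}\label{hodge}
In cases (T) and (C), to each complex geodesic $\fy$ one can associate a Hodge family $L$ and a real-linear isomorphism $W\simeq\J/\J_0$ with the following property. For $\z\in(-1,1)$, the normal Jacobi field corresponding to $\xi\in W$ vanishes at $\fy(\z)$ if and only if
\begin{equation}\label{van}
\xi+\z\xi^*\in L(\z).
\end{equation}
If $\psi$ is an automorphism of $\D$, the family associated to $\fy\circ\psi$ is isomorphic to $L\circ\psi$. In case (C), $L$ extends continuously to $\bar\D$ and stays positive there.
\end{thrm}

\begin{proof}
{\it Case (T).} On $H^1_-$ we take the complex conjugation and $\Omega(\xi,\eta):=-i\int_\Sigma\xi\wedge\eta$. Let $P$ be the plane spanned by $[\omega]$ and $[\bar\omega]$, and let $W$ be its $\Omega$-orthogonal complement. Let $H^{1,0}_\z\subset H^1_-$ be the space of anti-invariant holomorphic forms for the complex structure $\fy(\z)$. It depends holomorphically on $\z$. The plane $P$ is spanned by $[\omega+\z\bar\omega]\in H_\z^{1,0}$ and its conjugate, so
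$$H^{1,0}_\z=\C[\omega+\z\bar\omega]\oplus L(\z),\qquad L(\z):=W\cap H^{1,0}_\z .$$
By Riemann's bilinear relations, $L$ is a Hodge family. It does not depend on the parametrization of the disc.

Let $\pi:T^*M\to M$ be the projection. If $q$ varies in the direction $\phi$ on a fixed surface, then $[\omega]$ varies by the class of $\phi/2\omega$. This form is holomorphic on $\Sigma$, because $q$ is principal. Comparing dimensions, we find that $\ker d\pi=H^{1,0}$ in period coordinates.The plane $P$ is tangent to the orbit of $q$ under $GL^+(2,\R)$, so $d\pi(P)=E$. The tangent space of the unit cotangent bundle at $q$ is the sum of $W$ and of a real hyperplane of $P$. This hyperplane gives, together with $t\dot\gamma$, the space $\J_0$; hence $W\simeq\J/\J_0$. By (\ref{flow}), the Jacobi field of $\xi\in W$ is $\cosh t\;d\pi(\xi+\z\xi^*)$, where $\z=\tanh t$. It lies in $E$ if and only if $\xi+\z\xi^*\in P+H^{1,0}_\z=P\oplus L(\z)$, which is (\ref{van}).

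\medskip
{\it Case (C).} We first linearize (\ref{dual}), as in \cite{le1}. Let $e_1,\dots,e_m$ be a frame of $\ker\tilde\fy$. For a family of complex geodesics $\fy_\varepsilon$, with $\fy_0=\fy$, write
$$Y:=\partial_\varepsilon\fy_\varepsilon|_{\varepsilon=0}=f\fy'+\textstyle\sum y_je_j .$$
On $\partial\D$ the vector $Y$ is tangent to $\partial M$, so $\Re(\bar\z f)=0$ there, and $f\partial_\z$ is an infinitesimal automorphism of $\D$. After reparametrizing the $\fy_\varepsilon$, which does not change $y$, we have $f=0$. Put
$$p_j:=\partial_\varepsilon\tilde\fy_\varepsilon|_{\varepsilon=0}\cdot e_j,\qquad
Q(\z,y):=\tfrac{\varrho}{2}\,\mathrm{Hess}\,r\big(\textstyle\sum y_je_j,\sum y_je_j\big).$$
For $\z\in\partial\D$, $Q$ is a positive definite real quadratic form in $y\in\C^m$. Since $\partial r\cdot e_j=0$, differentiating (\ref{dual}) gives
\begin{equation}\label{rh}
p=\z\,\partial Q/\partial y\quad\mbox{ on }\partial\D .
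\end{equation}

Let $T_\z\subset\C^m\times\C^m$ be the real subspace defined by (\ref{rh}). It is totally real, of dimension $2m$, because the Hermitian part of $Q$ is non-degenerate. Set
$\Omega((y,p),(y',p')):=y\cdot p'-y'\cdot p$. By Euler's identity and its polarization,
\begin{equation}\label{euler}
\Re(\bar\z\,y\cdot p)=Q(\z,y)\quad\mbox{and}\quad\Re(\bar\z\,\Omega)=0\qquad\mbox{on }T_\z .
\end{equation}

Consider in particular a variation with fixed base point, in which $v$ moves in a direction $w\in\ker\tilde\fy(0)$, $w\ne0$. Then $f=0$, $y(0)=0$ and $w=\sum y_j'(0)e_j(0)$, so
\begin{equation}\label{hess}
g_v(w,w)=\Re\big(p(0)\cdot y'(0)\big)=\frac1{2\pi}\int_{\partial\D}Q(\z,y)\,|d\z|>0 .
\end{equation}
By homogeneity, $\C v$ is $g_v$-orthogonal to $\ker\tilde\fy(0)$ and $g_v$ is positive on it. So $F$ is strongly convex.

Let $\mathcal S$ be the space of maps $s=(y,p)$, holomorphic in $\D$ and continuous on $\bar\D$, that satisfy (\ref{rh}). We have obtained an injection $\J/\J_0\to\mathcal S$, under which the normal Jacobi field is $y$. If $s(0)=0$, then $y\cdot p/\z$ vanishes at $0$, so $Q(\z,y)$ has mean zero and $s=0$. Counting dimensions, we see that
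\begin{equation}\label{iso}
\J/\J_0\longrightarrow\mathcal S\longrightarrow\C^{2m},\qquad s\mapsto s(0),
\end{equation}
are both real isomorphisms.

Now let $c_\z$ be the antilinear involution of $\C^{2m}$ that fixes $T_\z$. We define $W$ to be the complex vector space of maps $\xi$, holomorphic in $\D$ and continuous on $\bar\D$, for which
$$\xi^*:=\bar\z\,c_\z\xi,\qquad\z\in\partial\D,$$
extends holomorphically to $\D$. Clearly $\xi^{**}=\xi$. We claim that
$$W\longrightarrow\mathcal S,\qquad\xi\longmapsto\xi+\z\xi^*,$$
is bijective. If $\xi+\z\xi^*=0$, then $i\xi\in\mathcal S$ and $\xi(0)=0$, so $\xi=0$. Conversely, given $s\in\mathcal S$, choose $\hat s\in\mathcal S$ with $\hat s(0)=is(0)$, and put $\xi:=(s-i\hat s)/2$. Then $c_\z\xi=(s+i\hat s)/2$ vanishes at $0$. So $\xi\in W$, and its image is $s$. This proves the claim, and, by (\ref{iso}), evaluation at $0$ is an isomorphism $W\to\C^{2m}$.

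From (\ref{euler}) we get $\Omega(\xi^*,\eta^*)=-\overline{\Omega(\xi,\eta)}$ on $\partial\D$, for $\xi,\eta\in W$. The function $\Omega(\xi,\eta)$ and its conjugate thus both extend holomorphically, so it is constant. This makes $\Omega$ a symplectic form on $W$, and shows that evaluation is an isomorphism at every point of $\bar\D$. Consequently
$$L(\z):=\{\xi=(y,p)\in W\ |\ y(\z)=0\}$$
is a holomorphic family of Lagrangian subspaces, continuous on $\bar\D$, and (\ref{van}) holds.

To prove positivity, take $\xi=(y,p)\neq0$, write $\xi^*=(y^*,p^*)$, and consider the holomorphic function $\chi:=y^*\cdot p+y\cdot p^*$. On $\partial\D$ we have $\xi=t_1+it_2$ and $\z\xi^*=t_1-it_2$, with $t_j=(y_j,p_j)\in T_\z$. By (\ref{euler}),
$$\Re\chi=2Q(\z,y_1)+2Q(\z,y_2)>0 .$$
So $\Re\chi>0$ on $\bar\D$. If $\xi\in L(\z_0)$, then the real number $\Omega(\xi^*,\xi)$ equals $\chi(\z_0)$, and is positive.

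Finally, the dual map of $\fy\circ\psi$ is $(\tilde\fy\circ\psi)/\psi'$, and $\psi'/|\psi'|=\psi/\z$ on $\partial\D$. It follows that
$$(y,p)\longmapsto\sqrt{\psi'}\,\big(y\circ\psi,\,(p\circ\psi)/\psi'\big)$$
identifies the spaces $W$ of $\fy$ and of $\fy\circ\psi$. It preserves $*$ and $\Omega$, and maps $L\circ\psi$ to the family of $\fy\circ\psi$.
\end{proof}

We now express (\ref{van}) in coordinates. Let $\epsilon_1,\dots,\epsilon_m$ be an orthonormal basis of $L(0)$. Then
$$L(\z)=\Big\{\textstyle\sum x_j\epsilon_j-\sum(S(\z)x)_j\epsilon_j^*\ \Big|\ x\in\C^m\Big\},$$
where the {\it period map} $S$ is holomorphic, with values in the Siegel disc of complex symmetric matrices of norm less than 1, and
$$S(\z)=A\z+B\z^2+C\z^3+\cdots.$$
Multiplying the basis by a number of modulus 1, we can multiply $S$ by any number of modulus 1. For $\xi=\sum(\alpha_j\epsilon_j^*+\bar\beta_j\epsilon_j)$, condition (\ref{van}) becomes
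\begin{equation}\label{vanS}
\alpha+\z\beta+S(\z)(\bar\beta+\z\bar\alpha)=0 .
\end{equation}

The next Proposition will provide the extremal examples.

\begin{prop}\label{real}
Let $s$ be a function holomorphic near $\bar\D$, with $s(0)=0$ and $|s|<1$. There is a domain as in (C), and a complex geodesic in it, whose normal Jacobi fields are the left hand sides of (\ref{vanS}) for $S=s\cdot\mathrm{Id}$.
\end{prop}
\begin{proof}
For $z$ near $\bar\D$ and $w\in\C^m$, put
$$Q(z,w):=\frac{|w|^2-\Re\big(\overline{z\,s(z)}\;w\cdot w\big)}{1-|s(z)|^2},\qquad
r:=|z|^2-1+Q+\kappa|w|^4 .$$
The set $\{r\le0\}$ lies in $\{|z|\le1,\ |w|\le\kappa^{-1/4}\}$. There the Hessian of $r$ is the sum of the positive definite form $2|dz|^2+2Q(z,dw)$, of a non-negative form, and of a term $O(|w|)$ independent of $\kappa$. So, for large $\kappa$, $\{r<0\}$ is strongly convex.

The map $\fy(\z)=(\z,0)$ is a complex geodesic, since $z$ is a left inverse of it, and $\tilde\fy=(1,0)$, $\varrho=1$. Equation (\ref{rh}) reads $(1-|s|^2)p=\z\bar y-\bar sy$. It is satisfied by
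$$p=\bar\beta+\z\bar\alpha,\qquad y=\alpha+\z\beta+sp,$$
and by (\ref{iso}) there are no other solutions.
\end{proof}

\section{Curvature of Teichm\"uller spaces and of convex domains}

\subsection{Universal bounds. }
We regard $\C^m$ as a real Euclidean space, with scalar product $\langle\cdot,\cdot\rangle$, and define
$$ax:=A\bar x,\qquad bx:=B\bar x,\qquad cx:=C\bar x .$$
These operators are symmetric. They are antilinear, so their spectra are symmetric about $0$ and their traces vanish.

\begin{prop}\label{formula}
Suppose that the normal Jacobi fields vanish according to (\ref{vanS}). Then $\|A\|<1$ and, for $v=\fy'(0)$, $R_v^\perp$ is conjugate to
\begin{equation}\label{R}
-1-3a+3D(1+a)^{-1},\qquad\mbox{where }D:=c-b(1+a)^{-1}b .
\end{equation}
Moreover, in the sense of quadratic forms,
\begin{equation}\label{cara}
-(1-a^2)\le D\le1-a^2 .
\end{equation}
\end{prop}
\begin{proof}
For real $\z$, let $\sigma x:=S(\z)\bar x$, so that $\sigma=a\z+b\z^2+c\z^3+\cdots$. Condition (\ref{vanS}) is $\alpha+Z\beta=0$, with $Z=(1+\z\sigma)^{-1}(\z+\sigma)$. Substituting $\z=t-t^3/3+\cdots$, we find
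$$Z=(1+a)\,t+b\,t^2+\big(c-(a+\tfrac13)(1+a)\big)t^3+O(t^4).$$
Lemma \ref{schw} shows that $1+a$ is invertible, and gives (\ref{R}). By the Schwarz lemma $\|a\|=\|A\|\le1$. As the spectrum of $a$ is symmetric and does not contain $-1$, we have $\|A\|<1$.

The complexification of $\C^m$ is $\C^m\oplus\C^m$. On it, $\sigma$ extends holomorphically to $\z\in\D$ as
$$(x,x')\longmapsto\big(S(\z)x',\ \overline{S(\bar\z)}\,x\big).$$
Hence $\tau:=\sigma/\z=a+b\z+c\z^2+\cdots$ has norm at most 1 on $\D$. Since $\|\tau(0)\|<1$, the maximum principle gives $\|\tau\|<1$. So, for a real vector $x\ne0$, the holomorphic function
$$h(\z):=\big\langle(1-\tau)(1+\tau)^{-1}x,x\big\rangle=h_0+h_1\z+h_2\z^2+\cdots$$
has positive real part, and Carath\'eodory's inequality gives $|h_2|\le2h_0$. Put $x':=(1+a)^{-1}x$. Expanding $(1-\tau)(1+\tau)^{-1}=2(1+\tau)^{-1}-1$, we obtain
$$h_0=\langle(1-a^2)x',x'\rangle,\qquad h_2=-2\langle Dx',x'\rangle,$$
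which proves (\ref{cara}).
\end{proof}

We set $G:=(1-A\bar A)^{-1}$ and
$$\mathcal B:=\tr(GB\bar G\bar B).$$
This is the squared Hilbert--Schmidt norm of $G^{1/2}B\bar G^{1/2}$, so it is non-negative, and it vanishes only if $B=0$. The central result of the paper is:

\begin{thrm}\label{main}
For the Teichm\"uller metric, and for the Kobayashi metric of a strongly convex domain, in complex dimension $n\ge2$:

(i) the flag curvature satisfies $-4\le K\le2+6\|A\|<8$;

(ii) the Ricci curvature satisfies $-4(2n-1)\le\Ric<4(n-2)$;

(iii) $\Ric(v)+\Ric(iv)=-4(n+1)-12\,\mathcal B\le-4(n+1)$.

\noindent In each dimension, these bounds are optimal in the class of strongly convex domains.
\end{thrm}
\begin{proof}
{\it (i)} By (\ref{R}), the eigenvalues of $R^\perp_v$ are those of the symmetric form $3D-(1+3a)(1+a)$ with respect to the positive form $1+a$. From (\ref{cara}),
$$-4(1+a)\ \le\ 3D-(1+3a)(1+a)\ \le\ (2-6a)(1+a).$$
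The remaining eigenvalue of $R_v$ on $v^\perp$ is $-4$, by Lemma \ref{split}.

{\it (ii)} The lower bound follows from {\it (i)}. Let $x_1,ix_1,\dots,x_m,ix_m$ be an orthonormal basis with $ax_j=s_jx_j$, $0\le s_j<1$. Put $d_j:=\langle Dx_j,x_j\rangle$ and $d_j':=\langle D(ix_j),ix_j\rangle$. As $c$ is antilinear and $b(1+a)^{-1}b\ge0$, we have $d_j+d_j'\le0$. Also $d_j'\le1-s_j^2$, by (\ref{cara}). Thus
$$\frac{d_j}{1+s_j}+\frac{d_j'}{1-s_j}\le\frac{2s_j\,d_j'}{1-s_j^2}\le2s_j ,$$
and $\Ric(v)\le-4-2m+6\sum s_j<4m-4$.

{\it (iii)} The vector $iv$ corresponds to $\fy(i\z)$, for which we may take the period map $-iS(i\z)$. This replaces $(a,b,c)$ by $(a,ib,-c)$, so the terms in $c$ cancel in the sum. Now
$$(1+a)^{-1}b=Gb-Gab,$$
where $Gb$ is antilinear and $Gab$ is linear. The real trace of the square of this operator is therefore $\mathrm{tr}_\R(Gb)^2+\mathrm{tr}_\R(Gab)^2$. When $b$ is replaced by $ib$, the first term, which equals $2\mathcal B$, is unchanged, and the second changes sign. The formula follows.

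For optimality we apply Proposition \ref{real}, with parameters $\rho,s_0\in(0,1)$. If $s=\rho\z^2$, then $R^\perp=-1-3\rho^2$, which tends to $-4$ as $\rho\to1$. If
$$s=\rho\,\z\,\frac{s_0-\z^2}{1-s_0\z^2},$$
then $A=\rho s_0$, $B=0$ and $C=-\rho(1-s_0^2)$. As $\rho\to1$, the eigenvalues of $R^\perp$ tend to $-4$ and $2+6s_0$, each with multiplicity $m$. Letting $s_0\to1$, we approach the upper bounds in {\it (i)} and {\it (ii)}. In {\it (iii)}, equality holds for the ball.
\end{proof}

\obs For $n=2$ the Ricci curvature is negative. This applies to $\T_{0,5}$, to $\T_{1,2}$, and to every strongly convex domain in $\C^2$.

\subsection{Positive curvature in Teichm\"uller space. }
We compute the limit of the curvature in the direction of a multiple Dehn twist.

\begin{thrm}\label{cusp}
Every Teichm\"uller space of dimension $n\ge2$ contains a family of unit vectors $v$ along which $n$ eigenvalues of $R_v$ on $v^\perp$ tend to $-4$, and the other $n-1$ tend to $2$. In particular, the flag curvature takes all the values in $[-4,2)$.
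\end{thrm}
\begin{proof}
Choose a pants decomposition, with curves $\gamma_1,\dots,\gamma_n$, and generic positive numbers $\ell_1,\dots,\ell_n$. Each pair of pants retracts onto a metric ribbon graph with the prescribed boundary lengths, whose vertices are trivalent, except for a univalent vertex at each puncture. This graph is a theta graph or a dumbbell if there is no puncture, a circle with a segment attached if there is one, and a segment if there are two. We glue to these graphs flat cylinders with circumference and height both equal to $\ell_j$. The result is a principal differential $q$.

Parametrize its disc by the upper half-plane, the point $z$ corresponding to the form $\Re\omega+z\,\Im\omega$. The translation $z\mapsto z+1$ is induced by the product of the Dehn twists about the $\gamma_j$. Each $\gamma_j$ has two lifts to $\Sigma$; let $c_j$ be their difference. The monodromy on anti-invariant homology is
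$$x\longmapsto x\pm\tfrac12\textstyle\sum(x\cap c_j)\,c_j .$$
The periods of $\omega$ on the $c_j$ are $\pm2\ell_j$, which vary independently. So the $c_j$ are linearly independent, and the monodromy is $1+\nu$, with $\nu^2=0$ and $\nu$ of rank $n$. It preserves $P$, on which $\nu$ has rank 1; hence $\nu$ has rank $m$ on $W$.

In a suitable real symplectic basis of $W$, the family $L$ is therefore given by a holomorphic map $\Pi$ to the Siegel upper half-space such that
$$\Pi(z+1)=\Pi(z)+N,$$
with $N$ real, symmetric and invertible. For $x\in\R^m$, the Nevanlinna representation gives $x\cdot\Pi x=\kappa z+f(z)$, where $\kappa\ge0$, $\Im f\ge0$, and $f'\to0$ as $z\to\infty$ in a vertical strip. Hence $\kappa=x\cdot Nx$ and $f$ is periodic. As $\Im f\ge0$, it is a holomorphic function of $e^{2\pi iz}$ on the whole unit disc. Thus $N>0$ and, after another real symplectic change of basis,
$$\Pi(z)=z\cdot\mathrm{Id}+i\,\mathrm{diag}(\delta_1,\dots,\delta_m)+O(e^{-2\pi\Im z}),\qquad\delta_j\ge0 .$$
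If some $\delta_j$ were zero, the maximum principle would give $\Pi_{jj}=z$. The Schwarz lemma, applied to the function $\Pi\mapsto\Pi_{jj}$ on the Siegel space, would then give $\|A\|\ge1$, against Proposition \ref{formula}. So all the $\delta_j$ are positive.

Let $v$ be a horizontal unit vector at the point $ih$, corresponding to the parametrization $z=ih(1+i\z)/(1-i\z)$. If we omit the exponential term in $\Pi$, the period map is diagonal and, up to a factor of modulus 1, its entries are
$$\frac{s_j\z}{1-i(1-s_j)\z},\qquad s_j:=\frac{h}{h+\delta_j} .$$
For this map $A$, $B$ and $C$ have the entries $s_j$, $is_j(1-s_j)$ and $-s_j(1-s_j)^2$. On the $j$-th coordinate line, $a$ has the eigenvalues $\pm s_j$, and
$$\|c(1+a)^{-1}\|\le1-s_j,\qquad\big(b(1+a)^{-1}\big)^2=s_j^2\,\frac{1-s_j}{1+s_j} .$$
As $h\to\infty$, the operator (\ref{R}) is thus $-1-3a+o(1)$, and its eigenvalues tend to $-4$ and $2$, each $m$ times.

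By Cauchy's estimates on $|\z|\le1/3$, where $\Im z\ge h/2$, the omitted term changes $A,B,C$ by $O(e^{-\pi h})$. Since $\|(1+a)^{-1}\|=O(h)$, it does not affect the limit. Lemma \ref{split} completes the proof.
\end{proof}

\obs The supremum of the flag curvature of $\T_{g,k}$ thus lies in $[2,8]$. We do not determine its exact value.

\subsection{Ricci curvature, Lyapunov exponents and the ball. }
Consider the function
$$u(v):=-\log\det(1-A\bar A),$$
which depends only on the complex line $\C v$. Along a complex geodesic it becomes a function on $\D$.

\begin{lem}\label{boch}
At $\z=0$ we have
$$\partial_\z u=2\,\tr(GB\bar A),\qquad\partial_\z\partial_{\bar\z}u=4\mathcal B-2\,\tr(A\bar A).$$
In particular, the gradient and the Laplacian of $u$ along complex geodesics are bounded in terms of $n$.
\end{lem}
\begin{proof}
By Theorem \ref{hodge}, the period map at another point is obtained by composing $S$ with automorphisms of $\D$ and of the Siegel disc. Up to unitary congruence, its first coefficient at the point $\z$ is
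$$X(\z)=(1-|\z|^2)(1-S\bar S)^{-1/2}\,S'\,(1-\bar SS)^{-1/2} ,$$
whose expansion is
$$X(\z)=A+2B\z+3C\z^2-|\z|^2(1-A\bar A)A+O(|\z|^3).$$
At $X=A$, the function $-\log\det(1-X\bar X)$ has differential $2\Re\tr(G\,dX\bar A)$ and Levi form $\tr(G\,dX\,\bar G\,d\bar X)$. This gives both formulas.

From {\it (ii)} and {\it (iii)} in Theorem \ref{main} we get $\mathcal B\le m$. Since $\bar AG^{1/2}=\bar G^{1/2}\bar A$, the Cauchy--Schwarz inequality gives $|\tr(GB\bar A)|^2\le\mathcal B\,\tr(A\bar A)\le m^2$.
\end{proof}

Let $\mu$ be an ergodic $SL(2,\R)$-invariant probability measure on the moduli space of principal differentials of unit norm; the basic example is the normalized Masur--Veech measure. The flow (\ref{flow}) has $n$ non-negative Lyapunov exponents on $H^1_-$, the largest being 1, and $g$ on the first cohomology of the closed surface. Let $\Lambda^-$ and $\Lambda^+$ be their respective sums.

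\begin{thrm}\label{mean}
The mean Ricci curvature of the Teichm\"uller metric is
$$\int\Ric\;d\mu=1-2n-3\Lambda^- .$$
For the Masur--Veech measure it equals $8-7g-3k-3\Lambda^+$.
\end{thrm}
\begin{proof}
In each complex geodesic, apply Green's formula to $u$ on the disc of radius 1 centred at the base point, and integrate with respect to $\mu$. All the integrands are bounded, by Lemma \ref{boch}. By invariance of $\mu$, the mean of $\partial_\z\partial_{\bar\z}u$ is then a multiple of the mean of the derivative of $u$ along the flow. This derivative is odd under $q\mapsto-q$, which preserves $\mu$. So both means vanish, and
$$2\int\mathcal B\,d\mu=\int\tr(A\bar A)\,d\mu .$$

The matrix $A$ is the second fundamental form of the Hodge bundle, restricted to $W$. The Kontsevich--Forni formula \cite{kon}, \cite{for}, in its version for invariant subbundles \cite{fmz}, says that $\int\tr(A\bar A)\,d\mu$ is the sum of the non-negative exponents of $W$, that is, $\Lambda^--1$. Since $\mu$ is invariant under rotations, Theorem \ref{main} {\it (iii)} gives
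$$\int\Ric\;d\mu=-2(n+1)-3(\Lambda^--1).$$

For the Masur--Veech measure on a stratum with singularities of orders $d_j$, Theorem 2 of \cite{ekz} gives
$$\Lambda^--\Lambda^+=\frac14\sum_{d_j\ \mathrm{odd}}\frac1{d_j+2}.$$
Here there are $k$ simple poles and $4g-4+k$ simple zeros, so $3\Lambda^-=3\Lambda^++g-1+k$. Substituting this and $n=3g-3+k$, we obtain the second formula.
\end{proof}

\obs Our results concern the Ricci curvature of the metric itself. The weighted Ricci curvature of \cite{ohta} contains further terms, which depend on the choice of a measure on $M$, and we do not estimate them.
\medskip

For convex domains, the same Lemma yields a rigidity statement.

\begin{thrm}\label{ball}
Let $M\subset\C^n$ be a bounded strongly convex domain with smooth boundary. If the Ricci curvature of its Kobayashi metric is constant, or if it is everywhere at least $-2(n+1)$, then $M$ is biholomorphic to the ball.
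\end{thrm}
\begin{proof}
The Hodge family of a complex geodesic is continuous and positive on $\bar\D$. So, as $\psi(0)$ tends to a point of $\partial\D$, $L\circ\psi$ converges locally uniformly to a constant Hodge family. The coefficients $A,B,C$ then tend to zero, and $\Ric$ tends to $-2(n+1)$. The first hypothesis therefore implies the second, which we now assume.

By Theorem \ref{main} {\it (iii)}, $B=0$ for every unit vector. By the first formula of Lemma \ref{boch}, $u$ is constant on each complex geodesic, and by the second one $A=0$ everywhere. So all the Hodge families are constant.

With the notation of the proof of Theorem \ref{hodge}, the elements of $\mathcal S$ with $y(0)=0$ are the $\xi+\z\xi^*$, $\xi\in L(0)$. The first component of such a $\xi$ now vanishes identically. Hence $y'(0)$ is antilinear in $\xi$, while $p(0)$ is linear. By (\ref{hess}), $g_v$ is invariant under multiplication by $i$ on $\ker\tilde\fy(0)$, and so on the whole tangent space.

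This means that the derivatives $\partial F^2/\partial v_j$ are antiholomorphic in $v\ne0$. They are homogeneous of degree one, so they are antilinear, by Hartogs' theorem. Thus $F^2=\sum v_j\,\partial F^2/\partial v_j$ is a smooth Hermitian metric. A theorem of Stanton \cite{sta} says that a complete hyperbolic manifold whose Kobayashi metric is smooth, Hermitian and equal to its Carath\'eodory metric is biholomorphic to the ball. It applies to $M$.
\end{proof}

\end{document}
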